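\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\dv}{\operatorname{div}}

\title[The second eigenvalue of the $p$-Laplacian]{Symmetry and exact multiplicity for the second eigenvalue of the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J92; 35P30; 35B06}
\keywords{$p$-Laplacian; second eigenvalue; nodal set; multiplicity; sliding method}

\begin{document}

\begin{abstract}
We prove that, for every $p>1$, the nodal set of any second Dirichlet eigenfunction of the $p$-Laplacian on a disc $B$ is a diameter, and that this eigenfunction is unique up to rotations and scalar multiples. Consequently,
$$
\lambda_2(p;B)=\lambda_3(p;B)=\tau_1(p;B)<\lambda_4(p;B),
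$$
where $\lambda_k$ are the variational eigenvalues and $\tau_1$ is the first eigenvalue of the half-disc. This turns inequalities of Audoux, Bobkov and Parini into equalities and settles, for the disc, their question on optimality. For balls and spherical shells in $\R^N$ we obtain the corresponding result, with multiplicity exactly $N$, when $p$ is close to $2$.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $p>1$, and let $\Omega\subset\R^N$, $N\ge2$, be a ball or a spherical shell centred at the origin. We study weak solutions $u\in W_0^{1,p}(\Omega)\setminus\{0\}$ of
\begin{equation}\label{eq:D}
-\Delta_pu=\lambda|u|^{p-2}u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
where $\Delta_pu=\dv(|\nabla u|^{p-2}\nabla u)$. The \emph{Krasnosel'ski\u{\i} genus} $\gamma(\mathcal A)$ of a symmetric set $\mathcal A$ is the least $k$ for which $\mathcal A$ admits a continuous odd map into $S^{k-1}$. The \emph{variational eigenvalues} are
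$$
\lambda_k(p;\Omega)=\inf_{\gamma(\mathcal A)\ge k}\ \max_{u\in\mathcal A}\int_\Omega|\nabla u|^p\,dx,
$$
where $\mathcal A$ runs over compact symmetric subsets of $\{u\in W_0^{1,p}(\Omega):\|u\|_{L^p}=1\}$. The number $\lambda_2(p;\Omega)$ is the least eigenvalue with a sign-changing eigenfunction, and we call its eigenfunctions \emph{second eigenfunctions}. The \emph{nodal domains} of a continuous function are the components of the set where it does not vanish.

There is a natural candidate for $\lambda_2(p;\Omega)$. For $e\in S^{N-1}$ put
$$
\Omega_e=\{x\in\Omega: x\cdot e>0\},\qquad \tau_1(p;\Omega)=\lambda_1(p;\Omega_e).
$$
The odd extension of the positive first eigenfunction of $\Omega_e$ solves \eqref{eq:D} with $\lambda=\tau_1(p;\Omega)$, see \cite{ADS,ABP}. We normalize it in $L^p(\Omega)$ and denote it by $\Psi_e$. When $p=2$, separation of variables shows that the second eigenfunctions are exactly the multiples of the $\Psi_e$, so that
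\begin{equation}\label{eq:chain}
\lambda_2(p;\Omega)=\dots=\lambda_{N+1}(p;\Omega)=\tau_1(p;\Omega)<\lambda_{N+2}(p;\Omega).
\end{equation}

For $p\ne2$ the available information is weaker. Second eigenfunctions of a ball are not radial. This was proved for the disc by Parini \cite{Par} for $p$ near $1$ and by Benedikt, Dr\'abek and Girg \cite{BDG} for all $p$, and in every dimension by Anoop, Dr\'abek and Sasi \cite{ADS}. Bobkov and Kolonitskii \cite{BK} showed that the nodal set reaches the boundary; see \cite{Bob1} for other classes of domains. The closest work to ours is that of Audoux, Bobkov and Parini \cite[Theorem~1.1]{ABP}, who proved
\begin{equation}\label{eq:ABP}
\lambda_2(p;\Omega)\le\dots\le\lambda_{N+1}(p;\Omega)\le\tau_1(p;\Omega).
\end{equation}
Recently Bobkov \cite{Bob2} obtained \eqref{eq:ABP} on balls for the eigenvalues defined by the cogenus. Two questions were left open in \cite{ABP}: whether $\lambda_2=\tau_1$, and whether $\tau_1<\lambda_{N+2}$. To our knowledge, neither has been answered for any $p\in(1,\infty)\setminus\{2\}$, even on the disc.

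We answer both questions on the disc for all exponents.

\begin{thm}\label{thm:disc}
Let $B\subset\R^2$ be the unit disc and let $p>1$. The second eigenfunctions of the $p$-Laplacian on $B$ are precisely the functions $c\Psi_e$ with $c\neq0$ and $e\in S^1$. In particular, the nodal set of each of them is a diameter. Moreover,
$$
\lambda_2(p;B)=\lambda_3(p;B)=\tau_1(p;B)<\lambda_4(p;B).
$$
\end{thm}

In higher dimensions, and on shells, we answer them for exponents near $2$.

\begin{thm}\label{thm:near2}
Let $\Omega\subset\R^N$, $N\ge2$, be a ball or a spherical shell. There is $\delta>0$ such that, for $|p-2|<\delta$, the second eigenfunctions are precisely the functions $c\Psi_e$ with $c\ne0$ and $e\in S^{N-1}$, and \eqref{eq:chain} holds.
\end{thm}

Let us describe the proof of Theorem~\ref{thm:disc}. Symmetrization provides a second eigenfunction $u$ which is monotone in the polar angle, and we have to show that $z(x)=u(x_1,x_2)+u(-x_1,x_2)$ vanishes. For $p\ne2$ the function $z$ need not be an eigenfunction, and Courant's theorem does not apply to it. Our substitute is that \emph{every nodal domain of $z$ meets both coordinate axes}. One axis comes from the homogeneity of the equation, the other from its invariance under rotations. Planar topology then prevents the normal derivative of $z$ from changing sign, and a Pohozaev identity forces it to vanish.

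This use of the Pohozaev identity is modelled on Lin's treatment of the linear problem \cite{Lin}. The rotation argument is a variational form of the sliding method \cite{BN}, based on Weierstrass' fields of extremals, cf.\ \cite{AAC}. It needs no strong comparison principle. Symmetrization and polarization were applied to nodal solutions in \cite{BWW,BK}. For the semilinear Lane--Emden equation on the disc, oddness of low-energy nodal solutions for large exponents was obtained by other methods in \cite{CLZ}.

Section~\ref{sec:prelim} collects the tools, Section~\ref{sec:proofs} contains the proofs, and Section~\ref{sec:final} gives some consequences and the cases which remain open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Known results}

We write $w^\pm=\max\{\pm w,0\}$ and $\sigma(x)=(-x_1,x_2,\dots,x_N)$. Eigenfunctions belong to $C^{1,\alpha}(\overline\Omega)$. The corresponding interior and boundary estimates for bounded solutions with bounded right-hand side are uniform for $p\in[3/2,3]$, see \cite{Lie}. An eigenfunction $u$ is real analytic in $\{u\ne0,\ \nabla u\ne0\}$. We freely use the strong maximum principle and Hopf's lemma \cite{Vaz}, the simplicity of the first eigenvalue \cite{Lind}, and the fact that second eigenfunctions have exactly two nodal domains \cite{DR}. We also need the following results.

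\begin{enumerate}
\item[(F1)] (See \cite{BK} and \cite[Lemma~1.1]{Bob1}.) The eigenvalue $\lambda_2$ is the minimum of
$$
\max\Big\{\frac{\int_\Omega|\nabla w^+|^p}{\int_\Omega (w^+)^p},\ \frac{\int_\Omega|\nabla w^-|^p}{\int_\Omega (w^-)^p}\Big\}
$$
over $w\in W^{1,p}_0(\Omega)$ with $w^\pm\not\equiv0$. For every minimizer $w$ there are $a,b>0$ such that $aw^+-bw^-$ is a second eigenfunction.
\item[(F2)] (\cite{BK}.) A second eigenfunction of a ball has interior zeros arbitrarily close to the boundary.
\item[(F3)] (Pohozaev identities for $C^1$ solutions, \cite{DMS}.) Eigenfunctions of the unit disc satisfy
$$
\int_{\partial B}|\nabla u|^p\,x_1\,ds=0,\qquad (p-1)\int_{\partial B}|\nabla u|^p\,ds=p\lambda\int_B|u|^p\,dx.
$$
\item[(F4)] (\cite{Szu}.) If $\lambda_k=\dots=\lambda_{k+m-1}$, then the set of associated normalized eigenfunctions has genus at least $m$.
\item[(F5)] (\cite{Ale}.) Let $z$ be a weak solution of $-\dv(A\nabla z)=bz$ in a planar domain, with $A$ bounded, measurable and uniformly elliptic, and $b\in L^q$ for some $q>1$. If $z$ vanishes on a nonempty open set, then $z\equiv0$.
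\end{enumerate}

For vectors or scalars $\xi,\zeta$ we set
$$
\Phi(\xi,\zeta)=|\zeta|^p-|\xi|^p-p|\xi|^{p-2}\xi\cdot(\zeta-\xi).
$$
Then $\Phi\ge0$, with equality only for $\xi=\zeta$. On bounded sets, $\Phi(\xi,\zeta)\le C|\xi-\zeta|^{\min\{p,2\}}$.

If $u$ and $v$ solve \eqref{eq:D} with the same $\lambda$, then $z=u-v$ satisfies
\begin{equation}\label{eq:lin}
-\dv(A\nabla z)=\lambda bz,\qquad A=\int_0^1DF(\nabla v+t\nabla z)\,dt,\quad b=(p-1)\int_0^1|v+tz|^{p-2}dt,
\end{equation}
where $F(\xi)=|\xi|^{p-2}\xi$. The eigenvalues of the symmetric matrix $A$ are comparable to $(|\nabla u|+|\nabla v|)^{p-2}$, and $b$ is comparable to $(|u|+|v|)^{p-2}$, with constants locally uniform in $p$.

\subsection{Auxiliary facts on eigenfunctions}

\begin{lem}\label{lem:half}
If a nodal domain of a second eigenfunction $u$ is contained in $\Omega_e$, then $u$ is a multiple of $\Psi_e$.
\end{lem}
\begin{proof}
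We may assume $\{u>0\}\subset\Omega_e$. Then $u^+\in W_0^{1,p}(\Omega_e)$ has Rayleigh quotient $\lambda_2\le\tau_1$, so $u^+=a\Psi_e^+$ with $a>0$. Hence $\{u<0\}\subset\Omega_{-e}$, and likewise $u^-=b\Psi_e^-$. By Hopf's lemma $\nabla\Psi_e\ne0$ on $\Omega\cap\{x\cdot e=0\}$. Since $u\in C^1$, we get $a=b$.
\end{proof}

\begin{lem}\label{lem:chain}
If every second eigenfunction is a multiple of some $\Psi_e$, then \eqref{eq:chain} holds.
\end{lem}
\begin{proof}
We have $\lambda_2=\tau_1$, so \eqref{eq:ABP} consists of equalities. The continuous odd map $u\mapsto\int_\Omega xu\,dx\in\R^N$ does not vanish on the set $\{\Psi_e:e\in S^{N-1}\}$ of normalized second eigenfunctions. This set therefore has genus at most $N$, and (F4) excludes $\lambda_2=\lambda_{N+2}$.
\end{proof}

\begin{lem}\label{lem:sard}
Let $u$ be an eigenfunction of the disc and let $Z=\{x\in B:u(x)\ne0,\ \nabla u(x)=0\}$. Then $Z\subset\R^2$ and $u(Z)\subset\R$ are Lebesgue null sets.
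\end{lem}
\begin{proof}
The first claim follows from Lou's theorem \cite{Lou}: if $-\Delta_pu=f$ with $f$ bounded, then $f=0$ a.e.\ on $\{\nabla u=0\}$.

The Morse--Sard theorem holds for planar $W^{2,1}_{\rm loc}$ functions \cite{BKK}. So for the second claim it suffices to prove $u\in W^{2,1}_{\rm loc}(G)$, where $G=\{u\neq0\}$. We argue as in \cite{DS}. In $G\setminus Z$ the derivative $u_i=\partial_iu$ satisfies
$$
-\dv(DF(\nabla u)\nabla u_i)=\lambda(p-1)|u|^{p-2}u_i.
$$
Let $\xi\in C_c^\infty(G)$ and $h_\varepsilon(t)=\operatorname{sign}(t)(|t|-\varepsilon)^+$. The function $\xi^2h_\varepsilon(u_i)$ has compact support in $G\setminus Z$. Testing with it, using Young's inequality and letting $\varepsilon\to0$, we obtain
$$
\int_{G\setminus Z}|\nabla u|^{p-2}|D^2u|^2\xi^2\,dx<\infty.
$$
In $G\setminus Z$ the equation gives $\lambda|u|^{p-1}\le C|\nabla u|^{p-2}|D^2u|$, whence $|D^2u|\le C|u|^{1-p}|\nabla u|^{p-2}|D^2u|^2$. Thus $|D^2u|\chi_{G\setminus Z}\in L^1_{\rm loc}(G)$, and $h_\varepsilon(u_i)\to u_i$ in $W^{1,1}_{\rm loc}(G)$.
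\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The disc}

Here $\Omega=B$ and $\lambda=\lambda_2(p;B)$, and we use polar coordinates $(r,\theta)$. The main step is the following proposition, which we prove through three lemmas.

\begin{prop}\label{prop:mono}
Let $u$ be a second eigenfunction which is even in $\theta$ and nonincreasing with respect to $\theta\in[0,\pi]$. Then $u$ is a multiple of $\Psi_{e_1}$.
\end{prop}

Set
$$
v=-u\circ\sigma,\qquad z=u-v=u+u\circ\sigma.
$$
The function $v$ satisfies the same assumptions as $u$, and $u=-v\circ\sigma$, so the roles of $u$ and $v$ can be exchanged. The function $z$ is even in $x_1$ and in $x_2$. Hence a nodal domain of $z$ which meets a coordinate axis is symmetric about that axis. Monotonicity in $\theta$ gives
\begin{equation}\label{eq:order}
u+v\ge0\quad\text{in }\overline B\cap\{x_1\ge0\}.
\end{equation}
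If $z\equiv0$, then $u$ vanishes on $\{x_1=0\}$ and Lemma~\ref{lem:half} applies. \emph{Until the end of the proof of Proposition~\ref{prop:mono} we assume $z\not\equiv0$.}

\begin{lem}\label{lem:axis1}
Every nodal domain $D$ of $z$ meets $\{x_1=0\}$.
\end{lem}
\begin{proof}
Otherwise we may assume that $D\subset\{x_1>0\}$ and $u>v$ in $D$. By \eqref{eq:order}, $u>0$ in $D$ and $u=v\ge0$ on $\partial D$. The set $\{v<0\}=\sigma(\{u>0\})$ is connected, avoids $\partial D$, and contains $\sigma(D)$, which is disjoint from $D$. So it does not meet $D$. Thus $v\ge0$ in $D$, and either $v\equiv0$ or $v>0$ there.

We claim that $u=0$ on $\partial D$. This is clear in the first case. In the second case we use the test functions of \cite{Lind}. Put $u_\varepsilon=u+\varepsilon$ and $v_\varepsilon=v+\varepsilon$. In $D$, test the equation for $u$ with $(u_\varepsilon^p-v_\varepsilon^p)/u_\varepsilon^{p-1}$ and the equation for $v$ with $(u_\varepsilon^p-v_\varepsilon^p)/v_\varepsilon^{p-1}$. Both functions are Lipschitz and vanish on $\partial D$. Subtracting, we get
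\begin{multline*}
\int_D\Big[v_\varepsilon^p\,\Phi(\nabla\log u_\varepsilon,\nabla\log v_\varepsilon)+u_\varepsilon^p\,\Phi(\nabla\log v_\varepsilon,\nabla\log u_\varepsilon)\Big]dx\\
=\lambda\int_D\Big[\Big(\frac u{u_\varepsilon}\Big)^{p-1}-\Big(\frac v{v_\varepsilon}\Big)^{p-1}\Big](u_\varepsilon^p-v_\varepsilon^p)\,dx.
\end{multline*}
The right-hand side tends to $0$ as $\varepsilon\to0$, by dominated convergence. Fatou's lemma yields $\nabla\log u=\nabla\log v$, that is, $u=cv$ in $D$ with a constant $c>1$. Since $u=v$ on $\partial D$, the claim follows.

So $D$ is a nodal domain of $u$ contained in a half-disc. Lemma~\ref{lem:half} gives $z\equiv0$, a contradiction.
\end{proof}

\begin{lem}\label{lem:axis2}
Every nodal domain $D$ of $z$ meets $\{x_2=0\}$.
\end{lem}
\begin{proof}
Otherwise we may assume that $D\subset\{x_2>0\}$ and $u>v$ in $D$. By Lemma~\ref{lem:axis1}, $\sigma(D)=D$. Therefore
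\begin{equation}\label{eq:equalE}
E(u)=E(v),\qquad\text{where }E(w)=\int_D(|\nabla w|^p-\lambda|w|^p)\,dx.
\end{equation}

\emph{Step 1: sliding $u$ down to $v$.} Let $(r,\theta)\in D$, and let $(\alpha,\beta)\subset(0,\pi)$ be the maximal interval containing $\theta$ such that $\{r\}\times(\alpha,\beta)\subset D$. Then
$$
u(r,\beta)=v(r,\beta)\le v(r,\theta)<u(r,\theta).
$$
Hence $T(r,\theta)=\min\{t\in[0,\pi]:u(r,t)\le v(r,\theta)\}$ is well defined, is nondecreasing in $\theta\in(\alpha,\beta)$, and satisfies
\begin{equation}\label{eq:T}
\theta<T(r,\theta)\le\beta,\qquad u(r,T(r,\theta))=v(r,\theta).
\end{equation}
For $s\in[0,\pi]$ define Lipschitz functions on the closed upper half-disc by
$$
u_s(r,\theta)=u(r,\min\{\theta+s,\pi\}),\qquad w_s=\max\{u_s,v\},
$$
and put
$$
D_s=\{x\in D:u_s(x)>v(x)\}=\{(r,\theta)\in D:\theta+s<T(r,\theta)\}.
$$
The open sets $D_s$ decrease from $D_0=D$ to $D_\pi=\emptyset$. In $D$ we have $w_0=u$ and $w_\pi=v$. In $D_s$ we have $\theta+s<\pi$, so $w_s$ coincides there with a rotation of $u$ and solves the equation.

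\emph{Step 2: the energy along the sliding.} Let $0\le s<s+h\le\pi$. The function $w_{s+h}-w_s$ is Lipschitz and bounded in modulus by $Ch$. It vanishes on $\overline D\setminus D_s$, because $u_{s+h}\le u_s\le v$ there. So it is an admissible test function for the equation of $w_s$ in $D_s$, and
\begin{align*}
E(w_{s+h})-E(w_s)&=\int_{D_s}\big[\Phi(\nabla w_s,\nabla w_{s+h})-\lambda\Phi(w_s,w_{s+h})\big]dx\\
&\ge\int_{D_s\setminus D_{s+h}}\Phi(\nabla u_s,\nabla v)\,dx-Ch^{\min\{p,2\}}.
\end{align*}
Take $h=\pi/n$ and sum over $s=0,h,\dots,(n-1)h$. By \eqref{eq:equalE},
$$
\int_D\Phi\big((\nabla u_{s_n(x)})(x),\nabla v(x)\big)\,dx\le Cn^{1-\min\{p,2\}}\to0,
$$
where $s_n(x)$ is the multiple of $h$ with $s_n<T-\theta\le s_n+h$. The polar components of $(\nabla u_{s_n(x)})(x)$ are the values of $(\partial_ru,r^{-1}\partial_\theta u)$ at $(r,\theta+s_n)$. They converge to the values at $(r,T)$. Fatou's lemma now gives
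\begin{equation}\label{eq:match}
(\partial_\theta u)(r,T(r,\theta))=\partial_\theta v(r,\theta)\quad\text{a.e.\ in }D.
\end{equation}

\emph{Step 3: $\partial_\theta v\ne0$ a.e.\ in $D\cap\{v\ne0\}$.} Suppose not. By Lemma~\ref{lem:sard} and analyticity, $\partial_\theta v$ vanishes identically on a component $V$ of $\{v\ne0,\ \nabla v\ne0\}$ which meets $D$. Consider the circle $\{|x|=r\}$ through a point of $V\cap D$. Both $v$ and $|\nabla v|$ are constant along its arcs lying in $V$, so its intersection with $V$ is relatively open and closed. Thus $v$ is constant on the whole circle, and so is $z=-v-v\circ\sigma$. The circle is then contained in $D$, which contradicts $D\subset\{x_2>0\}$.

\emph{Step 4: conclusion.} The radii $r$ with $(r,\pi/2)\in D$ form a nonempty open set. Choose one for which \eqref{eq:match} and Step~3 hold for a.e.\ $\theta$, and let $(\alpha,\beta)$ be the interval of Step~1 containing $\pi/2$. At $(r,\pi/2)$ we have $v=-u<u$, so $v<0$ there. By monotonicity, $v(r,\cdot)<0$ on $[\pi/2,\beta)$.

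The monotone function $T(r,\cdot)$ is differentiable a.e. Differentiating the identity in \eqref{eq:T} and using \eqref{eq:match} and Step~3, we find $\partial_\theta T=1$ a.e.\ in $(\pi/2,\beta)$. Since $T(r,\cdot)$ is nondecreasing, it follows that
$$
\beta\ge T(r,\theta)\ge T(r,\pi/2)+\theta-\pi/2\qquad\text{for }\pi/2<\theta<\beta.
$$
Letting $\theta\to\beta$ we get $T(r,\pi/2)\le\pi/2$, contrary to \eqref{eq:T}.
\end{proof}

\begin{lem}\label{lem:bdry}
We have $\nabla z=0$ on $\partial B$.
\end{lem}
\begin{proof}
The function $g(\theta)=-\partial_ru(1,\theta)=\lim_{r\to1}u(r,\theta)/(1-r)$ is continuous and nonincreasing on $[0,\pi]$. By symmetry it suffices to show that
$$
k(\theta):=-\partial_rz(1,\theta)=g(\theta)+g(\pi-\theta)
$$
vanishes on $(0,\pi/2)$.

First, $k$ does not change sign there. Suppose that $k(\theta_1)k(\theta_2)<0$ with $0<\theta_1<\theta_2<\pi/2$. Short radial segments ending at the boundary points $y_1,y_2$ with angles $\theta_1,\theta_2$ lie in distinct nodal domains $D_1,D_2$ of $z$. By Lemmas~\ref{lem:axis1} and~\ref{lem:axis2}, each $D_i$ meets both axes, and so is mapped into itself by $x\mapsto(|x_1|,|x_2|)$. Hence the closed quarter-disc contains a path in $D_1\cup\{y_1\}$ from $y_1$ to the $x_2$-axis, and a path in $D_2\cup\{y_2\}$ from $y_2$ to the $x_1$-axis. Their endpoints alternate along the boundary of the quarter-disc, so the paths intersect. This is impossible.

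The first identity in (F3) reads
$$
\int_0^{\pi/2}\big(|g(\theta)|^p-|g(\pi-\theta)|^p\big)\cos\theta\,d\theta=0.
$$
The integrand has the sign of $k(\theta)\,(g(\theta)-g(\pi-\theta))$, and the second factor is nonnegative. Hence this product vanishes identically on $(0,\pi/2)$.

Consequently, if $k(\theta)\ne0$, then $g$ is constant on $[\theta,\pi-\theta]$ and $k(\theta)=2g(\pi/2)$. So the continuous function $k$ takes only the values $0$ and $2g(\pi/2)$, and is constant. If this constant is nonzero, then $g$ is a nonzero constant. In that case $u$ has no interior zeros near $\partial B$, which contradicts (F2).
\end{proof}

It remains to deduce $z\equiv0$ from the vanishing of its Cauchy data. Some care is needed, since \eqref{eq:lin} degenerates at common critical points of $u$ and $v$.

\begin{proof}[Proof of Proposition~\ref{prop:mono}]
By Lemma~\ref{lem:bdry}, the extension of $z$ by zero belongs to $C^1(\R^2)$. Let $K\subset\overline B$ be its support. We claim that
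\begin{equation}\label{eq:crit}
\nabla u=0\quad\text{on }\partial K.
\end{equation}
Suppose that $x_0\in\partial K$ and $\nabla u(x_0)\ne0$, and let $V$ be a small disc centred at $x_0$. In $V\cap B$ the matrix $A$ of \eqref{eq:lin} is bounded and uniformly elliptic. The coefficient $b$ is bounded if $p\ge2$. If $p<2$, then $b\le C|u|^{p-2}$, which belongs to $L^q(V\cap B)$ for $1<q<1/(2-p)$ because $\nabla u(x_0)\ne0$. Put $A=I$ and $b=0$ in $V\setminus B$. Since $A\nabla z$ is continuous and vanishes on $\partial B$, equation \eqref{eq:lin} holds in all of $V$. As $z=0$ on the nonempty open set $V\setminus K$, (F5) gives $z\equiv0$ in $V$. This contradicts $x_0\in K$, and \eqref{eq:crit} is proved.

Fix a nodal domain $D$ of $z$. Let $K_0$ be the component of $K$ containing $D$, let $W$ be the unbounded component of $\R^2\setminus K_0$, and let $\Gamma=\partial W$. Since $\sigma(D)=D$, all these sets are $\sigma$-invariant. We have $\Gamma\subset\partial K_0\subset\partial K$. Moreover $\Gamma$ is connected, being the boundary of a complementary component of a planar continuum.

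By \eqref{eq:crit} and Lemma~\ref{lem:sard}, $u(\Gamma)$ is a connected null set, so $u$ is constant on $\Gamma$. Since $u+u\circ\sigma=z=0$ on $\Gamma$, the constant is zero. Thus
$$
u=0\quad\text{and}\quad\nabla u=0\quad\text{on }\Gamma.
$$

Put $O=\R^2\setminus\overline W$, so that $D\subset O\subset B$ and $\partial O\subset\Gamma$. A nodal domain of $u$ which meets $O$ is contained in $O$. At least one does, since $z\ne0$ in $D=\sigma(D)$. Take a disc inside this nodal domain which touches its boundary at a point $y$. By Hopf's lemma $\nabla u(y)\ne0$, so $y\notin\Gamma$. Hence $y\in O$, and $u$ changes sign near $y$. Therefore both nodal domains of $u$ lie in $O$, and $u=0$ on $\overline B\cap W$.

Finally, $\partial B\subset W\cup\Gamma$, so $\nabla u=0$ on $\partial B$. This contradicts the second identity in (F3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Let $u$ be any second eigenfunction and let $u^*$ be its circular rearrangement. On each circle $\{|x|=r\}$, the function $u^*$ is equimeasurable with $u$, even in $\theta$, and nonincreasing on $[0,\pi]$. Circular rearrangement maps nonnegative functions of $W_0^{1,p}(B)$ into $W_0^{1,p}(B)$ without increasing the $L^p$ norm of the gradient \cite{Bae,BS}. Since $(u^*)^+=(u^+)^*$ and $(u^*)^-=(u^-)^*\circ\sigma$, the function $u^*$ is a minimizer in (F1). By (F1) and Proposition~\ref{prop:mono},
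\begin{equation}\label{eq:star}
u^*=a\Psi_{e_1}^+-b\Psi_{e_1}^-\qquad\text{for some }a,b>0.
\end{equation}
This already gives $\lambda_2=\tau_1$. We now identify $u$ itself.

Fix $r\in(0,1)$. By \eqref{eq:star} and Hopf's lemma, the set $\{\theta:|u(r,\theta)|<t\}$ has measure $O(t)$ as $t\to0$. Hence all zeros of the $C^1$ function $u(r,\cdot)$ are simple. Also, the set $\{\theta:u(r,\theta)>0\}$ has measure $\pi$.

Let $x\ne y$ be points of this circle with $u(x)=u(y)>0$, and let $\rho$ be the reflection which exchanges them. Let $w$ be the polarization of $u$, equal to $\max\{u,u\circ\rho\}$ on the side of the mirror containing $x$ and to $\min\{u,u\circ\rho\}$ on the other side. Polarization preserves the $L^p$ norms of $u^\pm$ and of $\nabla u^\pm$, see \cite{BS,BWW}. By (F1), $w$ is therefore $C^1$ near $x$. This forces $\nabla u(x)=\nabla(u\circ\rho)(x)$, that is,
\begin{equation}\label{eq:refl}
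\partial_ru(x)=\partial_ru(y),\qquad\partial_\theta u(x)=-\partial_\theta u(y).
\end{equation}

Near each simple zero, $u(r,\cdot)$ takes all small positive values. Passing to the limit, we see that \eqref{eq:refl} holds for any two distinct zeros on the circle. Three nonzero numbers cannot be pairwise opposite, so there are exactly two zeros, $\theta_1(r)$ and $\theta_2(r)=\theta_1(r)+\pi$. By the implicit function theorem they are $C^1$ in $r$, and \eqref{eq:refl} gives $\theta_1'=-\theta_2'$. Hence both are constant, and the nodal domains of $u$ are half-discs. Lemmas~\ref{lem:half} and~\ref{lem:chain} finish the proof.
\end{proof}

\subsection{Exponents close to $2$}

We first recall the linear case. The second eigenspace $\mathcal E$ of the Laplacian on $\Omega$ is spanned by $\psi_j=f(|x|)x_j/|x|$, $1\le j\le N$, where $f>0$ is the radial factor of the first eigenfunction of $\Omega_{e_1}$. Indeed, after separation of variables one only has to exclude the second radial eigenfunction. Its derivative solves the radial equation of angular degree one and has two zeros before the outer radius, so its eigenvalue exceeds $\tau_1(2;\Omega)$. Moreover,
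\begin{equation}\label{eq:nondeg}
|\nabla\psi_1|+|D^2\psi_1|>0\quad\text{on }\overline\Omega.
\end{equation}
To see this, note that $\Delta\psi_1\ne0$ where $\psi_1\ne0$. At zeros of $\psi_1$ the gradient vanishes only on $\partial\Omega\cap\{x_1=0\}$, and there $\partial_r\partial_1\psi_1=f'/r\neq0$.

Suppose that Theorem~\ref{thm:near2} is false. By Lemma~\ref{lem:chain}, there are $p_n\to2$ and second eigenfunctions $u_n$, with $\|u_n\|_\infty=1$, which are not multiples of any $\Psi_e$. After rotations we may assume
\begin{equation}\label{eq:orth}
\int_\Omega u_n\psi_j\,dx=0,\qquad j=2,\dots,N.
\end{equation}
Put $\Lambda_n=\lambda_2(p_n;\Omega)$. Then $\limsup\Lambda_n\le\limsup\tau_1(p_n;\Omega)\le\lambda_2(2;\Omega)$. Along a subsequence, $u_n$ converges in $C^1(\overline\Omega)$ to an eigenfunction $u_0$ of the Laplacian. It is not a first eigenfunction, since otherwise Hopf's lemma would give $u_n$ a constant sign for large $n$. Hence $\Lambda_n\to\lambda_2(2;\Omega)$, and $u_0$ is a nonzero multiple of $\psi_1$.

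To pass to the limit in \eqref{eq:lin} we need the following bound.

\begin{lem}\label{lem:neg}
There are $\varepsilon,C>0$ such that $\int_\Omega(|\nabla u_n|^{-\varepsilon}+|u_n|^{-\varepsilon})\,dx\le C$ for all large $n$.
\end{lem}
\begin{proof}
We use a compactness argument of improvement-of-flatness type. Fix a small $\eta>0$, depending only on $N$. For $x\in\Omega$, $s>0$ and a matrix $Q\ne0$ with operator norm $|Q|$, call $(x,s,Q)$ \emph{flat} for $u_n$ if
$$
|\nabla u_n(y)-Q(y-x)|\le\eta s|Q|\qquad\text{for all }y\in\Omega\cap B_s(x).
$$

\emph{Step 1.} We claim that there are $\kappa\in(0,\eta)$, $s_0>0$ and $n_0$ with the following property. If $n\ge n_0$, $s\le s_0$, $(x,s,Q)$ is flat and $|\nabla u_n(x)|\le\eta\kappa s|Q|/8$, then $(x,\kappa s,Q')$ is flat for some $Q'$ with $|Q'|\ge|Q|/2$.

The number $\kappa$ will be fixed below in terms of $\eta$ and $N$. Suppose the property fails along a sequence with $n\to\infty$ and $s\to0$. On $B_1\cap s^{-1}(\Omega-x)$ put
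$$
w(y)=\frac{u_n(x+sy)-u_n(x)}{s^2|Q|},\qquad c=\frac{u_n(x)}{s^2|Q|}.
$$
Then $|\nabla w|\le2$, $|w|\le C$, and
$$
-\Delta_{p_n}w=\Lambda_ns^{p_n}|c+w|^{p_n-2}(c+w).
$$
Testing with a bump function shows that $s^{p_n}|c|^{p_n-1}$ is bounded. So, along a subsequence, the right-hand side converges uniformly to a constant, which is zero if $c$ stays bounded. Also, $w$ is constant on the rescaled boundary of $\Omega$.

By the uniform $C^{1,\alpha}$ estimates, $w$ converges in $C^1$, up to this boundary, to a function $w_0$ on $B_{3/4}\cap H$. Here $H$ is $\R^N$ or a half-space with $0\in\overline H$. The limit has constant Laplacian, is constant on $B_{3/4}\cap\partial H$, and satisfies $|\nabla w_0|\le2$. Hence $|D^3w_0|\le C_N$ in $B_{1/2}\cap H$.

We may assume $Q/|Q|\to Q_0$, so that $|\nabla w_0(y)-Q_0y|\le\eta$. Taylor's formula at $|y|=\sqrt\eta$ gives $|D^2w_0(0)-Q_0|\le C\sqrt\eta\le1/4$. If $\kappa\le\eta/(8C_N)$, then
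$$
|\nabla w_0(y)-D^2w_0(0)y|\le\eta\kappa/8+C_N\kappa^2\le\eta\kappa/4\qquad\text{in }B_\kappa\cap H.
$$
So $Q'=|Q|D^2w_0(0)$ has the required properties far enough along the sequence. This contradiction proves the claim.

\emph{Step 2.} By \eqref{eq:nondeg} there is $m>0$ such that $|D^2u_0|\ge m$ wherever $|\nabla u_0|\le m$. After decreasing $s_0$ and increasing $n_0$, we find $t_0\in(0,\eta\kappa s_0m/8)$ with the following property: if $n\ge n_0$ and $|\nabla u_n(x)|\le t_0$, then $|D^2u_0(x)|\ge m$ and $(x,s_0,D^2u_0(x))$ is flat. Put
$$
s_i=\kappa^is_0,\qquad S_j=\{x\in\Omega:|\nabla u_n(x)|\le t_0(\kappa/2)^j\}.
$$
By Step~1 and induction, each $x\in S_j$ has flat triples $(x,s_i,Q_i)$ with $|Q_i|\ge2^{-i}m$ for $0\le i\le j$. For $y\in S_j\cap B_{s_i}(x)$ this gives $|Q_i(y-x)|\le2\eta s_i|Q_i|$. So $S_j\cap B_{s_i}(x)$ lies in a slab of width $4\eta s_i$. It can therefore be covered by at most $C_N'\eta\kappa^{-N}$ balls of radius $s_{i+1}$ centred in $S_j$.

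With $\eta$ chosen so that $C_N'\eta\le1/2$, iteration yields $|S_j|\le C2^{-j}$, uniformly in $n$. Thus $\int_\Omega|\nabla u_n|^{-\varepsilon}\le C$ whenever $(2/\kappa)^\varepsilon<2$.

\emph{Step 3.} Testing the equation with $u_n(|u_n|+t)^{-1/2}$ and letting $t\to0$, we get $\int_\Omega|\nabla u_n|^{p_n}|u_n|^{-1/2}\le C$. Since
$$
|u_n|^{-\varepsilon'}=\big(|\nabla u_n|^{p_n}|u_n|^{-1/2}\big)^{2\varepsilon'}|\nabla u_n|^{-2p_n\varepsilon'},
$$
the Cauchy--Schwarz inequality and Step~2 bound $\int_\Omega|u_n|^{-\varepsilon'}$ for small $\varepsilon'>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:near2}]
Let $v_n=-u_n\circ\sigma$ and $z_n=u_n-v_n$. By Lemma~\ref{lem:half}, $z_n\not\equiv0$. Since $z_n$ is even in $x_1$, \eqref{eq:orth} shows that it is $L^2$-orthogonal to $\mathcal E$.

Let $A_n,b_n$ be the coefficients in \eqref{eq:lin}. Both $u_n$ and $v_n$ converge to $u_0$ in $C^1(\overline\Omega)$, so $A_n\to I$ and $b_n\to1$ a.e. Furthermore,
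$$
|A_n|+|A_n^{-1}|\le C\big(1+|\nabla u_n|^{-|p_n-2|}\big),\qquad b_n\le C\big(1+|u_n|^{-|p_n-2|}\big).
$$
By Lemma~\ref{lem:neg}, $A_n^{\pm1/2}\to I$ and $b_n\to1$ in $L^q(\Omega)$ for every $q<\infty$.

Let $\zeta_n$ be the multiple of $z_n$ for which $Y_n=A_n^{1/2}\nabla\zeta_n$ has unit norm in $L^2$. Equation \eqref{eq:lin} gives $\Lambda_n\int_\Omega b_n\zeta_n^2\,dx=1$. Along a subsequence $Y_n\rightharpoonup Y$ in $L^2$. Then $\nabla\zeta_n$ and $A_n\nabla\zeta_n$ both converge weakly to $Y$ in $L^q$ for every $q\in(1,2)$. By Rellich's theorem, $\zeta_n\to\zeta$ in $L^r(\Omega)$ for some $r>2$. The limit has zero trace and $\nabla\zeta=Y\in L^2$, so $\zeta\in W_0^{1,2}(\Omega)$. Passing to the limit, we obtain
$$
-\Delta\zeta=\lambda_2(2;\Omega)\zeta,\qquad\lambda_2(2;\Omega)\int_\Omega\zeta^2\,dx=1.
$$
So $\zeta$ is a nonzero element of $\mathcal E$ which is orthogonal to $\mathcal E$, a contradiction.
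\end{proof}

\section{Final remarks and open questions}\label{sec:final}

Theorem~\ref{thm:disc} and (F1) show that two half-discs form an optimal partition of the disc: any two disjoint nonempty open sets $\omega_1,\omega_2\subset B$ satisfy
$$
\max\{\lambda_1(p;\omega_1),\lambda_1(p;\omega_2)\}\ge\tau_1(p;B).
$$
The theorem also implies that $\tau_1(p;B)$ is strictly below the second radial eigenvalue. The proof of this inequality in \cite{BDG} is computer-assisted, and we have not used it.

The eigenvalues defined by the cohomological index or by the cogenus are not smaller than $\lambda_k$, and on balls they also satisfy \eqref{eq:ABP}, see \cite{Bob2}. Hence, on balls, \eqref{eq:chain} holds for these two sequences as well whenever one of our theorems applies.

The following questions are not settled here.
\begin{enumerate}
\item Does \eqref{eq:chain} hold for all $p>1$ on balls of dimension $N\ge3$? The main obstacle is Lemma~\ref{lem:axis2}. A shift of the polar angle is no longer an isometry, and we cannot exclude a ring-shaped nodal domain of $z$ around the symmetry axis.
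\item Does \eqref{eq:chain} hold for all $p>1$ on planar annuli? There the Pohozaev identity has two boundary terms, which may cancel.
\item Let $\tau_k(p;B)$ be the first eigenvalue of a sector of angle $\pi/k$. It is shown in \cite{ABP} that $\lambda_{2k+1}(p;B)\le\tau_k(p;B)$. By Theorem~\ref{thm:disc}, equality holds for $k=1$ and all $p$. For which $p$ does it hold when $k=2$?
\end{enumerate}

\end{document}
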